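\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theoremx}{Theorem}
\renewcommand{\theTheoremx}{\Alph{Theoremx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}

\begin{document}
\title[Nilpotence of Frobenius does not specialize]{Nilpotence of Frobenius on coherent cohomology does not specialize in smooth families}
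\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koll\'ar proved that a fibration of smooth complex projective varieties satisfies $R^if_*\cO=0$ for $i>0$ whenever its general fiber has no higher cohomology of the structure sheaf. We show that in every odd characteristic this fails even modulo Frobenius nilpotence, and even for smooth morphisms to a curve. As an application, we obtain families of cones over smooth varieties in which $F$-rational singularities specialize to one that is not weakly $F$-nilpotent.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. If $V$ is a projective scheme over $k$, then the $p$th power map induces Frobenius actions
\[
F:H^i(V,\cO_V)\to H^i(V,\cO_V),
\]
whose fixed vectors form the \'etale cohomology groups $H^i(V,\FF_p)$. We call $V$ \emph{$\FF_p$-acyclic} if it is connected and $F$ is nilpotent for every $i>0$. For smooth $V$ this says that the cones over $V$ have $F$-nilpotent singularities \cite{ST17}.

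Let $f:X\to C$ be a surjective morphism of smooth complex projective varieties whose general fiber is connected and has no higher cohomology of the structure sheaf. Koll\'ar showed that $R^if_*\cO_X=0$ for all $i>0$ \cite[Theorem~7.1]{Kol86}. This is false in characteristic $p$. For instance, in characteristic $2$ classical Enriques surfaces specialize to supersingular ones, which have $H^1(\cO)\neq0$; see \cite{Lie15}. But the classes that appear in that example are killed by Frobenius. One is led to ask whether nilpotent classes are the only obstruction.

\begin{question}
Let $f:X\to C$ be a projective surjective morphism of smooth varieties over $k$ whose geometric generic fiber is smooth and $\FF_p$-acyclic. Is Frobenius nilpotent on $R^if_*\cO_X$ for all $i>0$? Equivalently, is every fiber of $f$ $\FF_p$-acyclic?
\end{question}

Several results point toward a positive answer. It holds for birational $f$, by Chatzistamatiou and R\"ulling \cite{CR11}. The $p$-rank of a curve or of an abelian variety can only drop under specialization, and so can the dimension of $H^i(-,\QQ_p)$ in any smooth proper family \cite{Cre86}. For regular models in mixed characteristic, Berthelot, Esnault and R\"ulling proved the analogue of Koll\'ar's theorem for Witt vector cohomology with $p$ inverted \cite{BER12}.

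The known negative results concern other situations. Baudin, Bernasconi and Kawakami showed that Grauert--Riemenschneider vanishing fails modulo Frobenius nilpotence \cite{BBK23}, but there the base is singular. Li and Liu showed that specialization need not be injective on mod $p$ \'etale cohomology \cite{LL22}, but they work in mixed characteristic and their generic fiber has cohomology of its own. To our knowledge the Question was open even for smooth $f$. We answer it in the negative, with the strongest form of the hypothesis.

\begin{Theoremx}\label{Main family}
Let $p$ be odd. There are a smooth affine curve $C$ over $k$, a point $0\in C$, and a smooth projective morphism $f:X\to C$ with connected fibers of dimension $2p-1$ such that:
\begin{enumerate}
\item $H^i(X_c,\cO_{X_c})=0$ for all $i>0$ and all $c\neq 0$.
\item $H^i(X_0,\FF_p)\cong\FF_p$ if $0\leq i\leq 2p-2$ and $i\equiv 0,3 \pmod 4$, and $H^i(X_0,\FF_p)=0$ otherwise.
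\end{enumerate}
For the positive $i$ listed in $(2)$, the sheaf $R^if_*\cO_X$ is supported at $0$ and has a nonzero section fixed by Frobenius.
\end{Theoremx}

Thus the higher $p$-ranks of a smooth projective variety can all vanish generically and then jump up. By taking fiber powers, the jump can be made arbitrarily large. In the other direction, Proposition~\ref{positive cases} shows that the Question has a positive answer for smooth families of curves and surfaces over a curve. Our method leaves open the case $p=2$, as well as relative dimensions $3$ and $4$.

Cones over elliptic curves show that $F$-nilpotence is not an open condition in families of cones over smooth varieties. Theorem~\ref{Main family} implies that it is not a closed condition either.

\begin{Theoremx}\label{Main rings}
Let $p$ be odd. There is a flat family of normal standard graded $k$-algebras $R_c$ of dimension $2p$, parametrized by a smooth curve, such that:
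\begin{enumerate}
\item The varieties $\Proj R_c$ form a smooth family.
\item $R_c$ is $F$-rational for all $c\neq0$.
\item $R_0$ has $F$-depth $4$. In particular, it is not weakly $F$-nilpotent.
\end{enumerate}
\end{Theoremx}

To prove Theorem~\ref{Main family} we let $\ZZ/p$ act freely on a fixed variety $Z$, and on a family of elliptic curves by translations which become trivial on one fiber. We then take the diagonal quotient. This device is due to Bhatt, Morrow and Scholze \cite[Section~2.1]{BMS18} and was generalized in \cite{LL22}. The quotient always has cohomology on its generic fiber, and our task is to remove all of it while keeping some on the special fiber. We do so by dividing by one more involution. For that to work $Z$ must have the least cohomology that a free action permits, which the complete intersections of Godeaux and Serre \cite{Ser58} generally do not. The following result supplies such a $Z$.

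\begin{Theoremx}\label{Main action}
Let $p$ be odd and let $G$ be the dihedral group of order $2p$. There is a smooth projective $G$-variety $Z$ of dimension $n=2p-2$ on which the subgroup of order $p$ acts freely and for which
\[
\dim_k H^i(Z,\cO_Z)=
\begin{cases}
1 & \text{if } i=0,\\
p-1 & \text{if } i=n,\\
0 & \text{otherwise.}
\end{cases}
\]
\end{Theoremx}

Section~\ref{Preliminaries} collects background material and records the cases in which the Question has a positive answer. Theorem~\ref{Main action} is proved in Section~\ref{Action section} and Theorem~\ref{Main family} in Section~\ref{Family section}. In Section~\ref{Ring section} we prove Theorem~\ref{Main rings} and draw consequences for parameter ideals and for cohomological dimension.

\section{Preliminaries}\label{Preliminaries}

\subsection{Frobenius actions}
A finite-dimensional $k$-vector space with a $p$-linear endomorphism $F$ is the direct sum of a part on which $F$ is nilpotent and a part on which it is bijective. The latter, called the \emph{stable part}, has a basis of fixed vectors, and $F-1$ is surjective on the whole space \cite[Section~14]{Mum70}. For a projective $k$-scheme $V$, the Artin--Schreier sequence therefore gives
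\[
H^i(V,\FF_p)=H^i(V,\cO_V)^{F=1},
\]
and the dimension of this group over $\FF_p$ equals the dimension of the stable part over $k$.

\subsection{Relative Frobenius and specialization}
Let $f:X\to C$ be a flat projective morphism to a smooth curve, let $0\in C$ be a closed point, and let $t$ be a uniformizer of $\widehat{\cO}_{C,0}$. We write $mX_0$ for the subscheme defined by $t^m$, and we set
\[
N^i=(R^if_*\cO_X)_0\otimes\widehat{\cO}_{C,0}=\varprojlim_m H^i(mX_0,\cO).
\]
For $q=p^e$, raising to the $q$th power defines a map $F^e_X:\cO_{X_0}\to\cO_{qX_0}$. This is the sheaf version of the relative Frobenius of Polstra and Quy \cite[Section~4]{PQ19}. Its composites with the restriction $\cO_{qX_0}\to\cO_{X_0}$, in the two possible orders, are the maps $F^e$ of $\cO_{X_0}$ and of $\cO_{qX_0}$. It gives a short proof of the following standard fact.

\begin{lemma}\label{lifting}
The restriction map $N^i\to H^i(X_0,\cO)$ is bijective on the elements fixed by $F$.
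\end{lemma}

\begin{proof}
Let $\alpha\in H^i(X_0,\cO)$ be fixed by $F$, and put $\alpha_e=F^e_X(\alpha)$ in $H^i(p^eX_0,\cO)$. Both $F(\alpha_e)$ and the restriction of $\alpha_{e+1}$ to $p^eX_0$ equal $F^e_X(F\alpha)=\alpha_e$. So the $\alpha_e$ define a fixed element of $N^i$ lifting $\alpha$. If $\beta$ is any fixed lift of $\alpha$, then its image $\beta_e$ in $H^i(p^eX_0,\cO)$ satisfies $\beta_e=F^e(\beta_e)=F^e_X(\alpha)=\alpha_e$.
\end{proof}

The next proposition is not needed for the construction, but it shows what a counterexample has to look like.

\begin{proposition}\label{positive cases}
Suppose that $X_0$ is reduced and connected and that the geometric generic fiber of $f$ is $\FF_p$-acyclic.
\begin{enumerate}
\item Let $i>0$. If $F$ is injective on $H^{i-1}(X_0,\cO)$, then $H^i(X_0,\FF_p)=0$. In particular $H^1(X_0,\FF_p)=0$.
\item If $f$ is smooth, then $\sum_i(-1)^i\dim H^i(X_0,\FF_p)=1$.
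\item If $f$ is smooth of relative dimension at most $2$, then $X_0$ is $\FF_p$-acyclic.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), the space $H^{i-1}(X_0,\cO)$ is spanned by fixed vectors, so $N^{i-1}$ maps onto it by Lemma~\ref{lifting}. The long exact sequence for multiplication by $t$ then shows that $N^i$ is torsion free. Frobenius is nilpotent on $N^i[1/t]$ by hypothesis, so $N^i$ has no nonzero fixed element. Now apply Lemma~\ref{lifting} again.

For (2), the Euler characteristics with coefficients in $\FF_p$ and in $\QQ_p$ agree. The dimension of $H^i(-,\QQ_p)$ is the multiplicity of the slope $0$ in crystalline cohomology \cite[II.5]{Ill79}, and this does not increase under specialization \cite{Cre86}. It is zero on the geometric generic fiber when $i>0$. Finally, (3) follows from (1) and (2).
\end{proof}

\subsection{Quotients by involutions}
We assume for the rest of the paper that $p$ is odd.

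\begin{lemma}\label{involution}
Let $Y\to C$ be a smooth projective morphism to a smooth affine curve, with connected fibers of dimension $d$. Let $\tau$ be an involution of $Y$ over $C$ which is nontrivial on every fiber. Then there is a smooth projective morphism $X\to C$, with connected fibers of dimension $d$, such that
\[
H^i(X_c,\cO)\cong H^i(Y_c,\cO)^\tau
\]
compatibly with Frobenius, for all $i$ and all closed points $c\in C$.
\end{lemma}

\begin{proof}
Since $2$ is invertible, near a fixed point we can choose \'etale coordinates $a_1,\ldots,a_r,b_1,\ldots,b_s$ relative to $C$ with $\tau a_i=a_i$ and $\tau b_j=-b_j$. Here $s\geq1$, and the fixed locus is defined by the $b_j$. Thus the fixed locus is smooth over $C$. Its blowup $\widetilde Y$ is smooth over $C$ as well, and its formation commutes with passage to fibers.

The fixed locus of $\tau$ on $\widetilde Y$ is the exceptional divisor. A typical chart has coordinates $a_i$, $b_1$ and $b_j/b_1$ for $j\geq2$, and $\tau$ changes the sign of $b_1$ only. Hence $X=\widetilde Y/\tau$ is smooth and projective over $C$. By averaging, $X_c=\widetilde Y_c/\tau$ and $H^i(X_c,\cO)=H^i(\widetilde Y_c,\cO)^\tau$. Blowing up a smooth center in a smooth variety does not change the cohomology of the structure sheaf.
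\end{proof}

\subsection{\texorpdfstring{$F$}{F}-nilpotent rings}
Let $(R,\fm)$ be a local ring of characteristic $p$ and dimension $d$. The \emph{$F$-depth} of $R$ is the least $i$ for which Frobenius is not nilpotent on $H^i_\fm(R)$ \cite{Lyu06}. The ring is \emph{weakly $F$-nilpotent} if its $F$-depth is $d$. It is \emph{$F$-nilpotent} if, in addition, Frobenius is nilpotent on the tight closure of zero in $H^d_\fm(R)$. Excellent $F$-rational rings are $F$-nilpotent. For graded rings these terms refer to the localization at the homogeneous maximal ideal.

\section{Free actions with small cohomology}\label{Action section}

We realize $G$ as the group of maps $i\mapsto\pm i+a$ of $\FF_p$. Let $\sigma(i)=i+1$ and $\tau(i)=-i$, and let $P=\langle\sigma\rangle$. The group $G$ acts on $\PP^{p-1}$ by permuting the coordinates $x_i$, $i\in\FF_p$. Since $\sigma$ is a single unipotent Jordan block, its only fixed point is $o=(1:\cdots:1)$.

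Put $e=\sum x_i$. Let $w$ be the reduction modulo $p$ of the integer polynomial $(\sum x_i^p-e^p)/p$. Fix $\varepsilon\in k\setminus\FF_p$ and consider the forms of degree $p$
\[
A=w+\varepsilon e^p,\qquad B=\prod_{i\in\FF_p}z_i,\quad\text{where } z_i=x_{i+1}-x_{i-1}.
\]
The form $A$ is $G$-invariant, while $\sigma B=B$ and $\tau B=-B$. Moreover $A(o)=1$ and $B(o)=0$.

\begin{lemma}\label{transversal}
The hypersurface $S=V(A)$ is smooth, and $B$ cuts out a simple normal crossing divisor on $S$.
\end{lemma}

\begin{proof}
For $I\subseteq\FF_p$ let $L_I$ be the linear space defined by the $z_i$ with $i\in I$. The pairs $\{i-1,i+1\}$ are the edges of a cycle of length $p$. So any $p-1$ of the $z_i$ are linearly independent, and $L_I=\{o\}$ when $|I|\geq p-1$. As $o\notin S$, it suffices to show that $S$ meets $L_I$ transversally whenever $|I|\leq p-2$, including $I=\emptyset$.

On such an $L_I$ the coordinates fall into $p-|I|\geq2$ blocks of equal coordinates. Let $\xi_j$ be the common value on the $j$th block and let $m_j$ be its size, so that $1\leq m_j\leq p-1$. Since $\partial A/\partial x_i=x_i^{p-1}-e^{p-1}$, we have
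\[
\frac{\partial (A|_{L_I})}{\partial \xi_j}=m_j\big(\xi_j^{p-1}-e^{p-1}\big).
\]
Suppose that these all vanish at a point of $L_I$. Then $e\neq0$ there, and after scaling to $e=1$ every $\xi_j$ lies in $\FF_p$. Thus $w$ takes a value in $\FF_p$ at this point, and $A=w+\varepsilon$ is nonzero.
\end{proof}

Let $\Lambda$ denote the projective line with coordinate $\lambda$, on which $\sigma$ acts trivially and $\tau$ acts by $\lambda\mapsto-\lambda$. We now resolve the pencil spanned by $A$ and $B$.

\begin{proposition}\label{pencil}
There are a smooth projective $G$-variety $W$ of dimension $p-1$ and an equivariant morphism $\pi:W\to\Lambda$ with the following properties.
\begin{enumerate}
\item $P$ has a unique fixed point $o\in W$, and $\pi(o)=0$.
\item $\pi$ is smooth over the complement of a finite set $\Sigma\subseteq\Lambda\setminus\{\infty\}$.
\item $H^*(W,\cO_W)=k$, and $H^*(W,\pi^*\cO(-1))$ is one-dimensional and concentrated in degree $p-1$.
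\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $a,b$ are sections of a line bundle on a smooth variety, that $S=V(a)$ is smooth, and that $b$ cuts out a divisor $\Delta$ on $S$. Blow up a smooth center contained in $\Supp\Delta$, and divide $a$ and $b$ by the equation of the exceptional divisor to obtain $a'$ and $b'$. Then $S'=V(a')$ is the blowup of $S$ along the same center, so it is smooth. The divisor that $b'$ cuts on $S'$ is the pullback of $\Delta$ minus the preimage of the center. If the center is a divisor on $S$, then $S'=S$ and we have simply subtracted the center from $\Delta$.

Start with $A$ and $B$ on $\PP^{p-1}$, using Lemma~\ref{transversal}. First blow up the strict transforms of the strata of $\Delta$ of codimension at least $2$ in $S$, in order of increasing dimension. Each of these centers is smooth and $G$-stable. Afterwards $\Supp\Delta$ still has simple normal crossings, and two of its components meet only if they come from nested strata. So distinct components in one $G$-orbit are disjoint. Next, blow up a $G$-orbit of components of $\Delta$, and repeat until $\Delta=0$. On the resulting variety $W$ the pencil has no base points, and we let $\pi=B/A$.

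All centers lie over $V(A)$, which does not contain $o$. This gives (1). The scheme-theoretic fiber $\widetilde S=\pi^{-1}(\infty)$ is smooth and $\pi$ is proper, which gives (2). The varieties $W$ and $\widetilde S$ arise from $\PP^{p-1}$ and from a smooth hypersurface of degree $p$ in $\PP^{p-1}$ by blowing up smooth centers. Hence $H^*(W,\cO)=k$, while $H^i(\widetilde S,\cO)$ is $k$ for $i=0$ and $i=p-2$ and is zero otherwise. Now (3) follows from the sequence $0\to\pi^*\cO(-1)\to\cO_W\to\cO_{\widetilde S}\to0$.
\end{proof}

The variety $Z$ will be a divisor in a product of such pencils, in the manner of Schoen's fiber products of elliptic surfaces \cite{Sch88}.

\begin{proof}[Proof of Theorem~\ref{Main action}]
Let $G$ act on $\PP^1$ by $y\mapsto\pm y+a$. The map $u:\PP^1\to\Lambda$ given by $u(y)=y^p-y$ is equivariant, and it is \'etale over $\Lambda\setminus\{\infty\}$. Put
\[
T=\PP^1\times W\times W,\qquad \Phi=(u,\pi,\pi):T\to\Lambda^3.
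\]
Choose $\gamma\in k^\times$ with $\gamma\lambda\lambda'\neq\pm1$ for all $\lambda,\lambda'\in\Sigma$. Let $D\subseteq\Lambda^3$ be the divisor of multidegree $(1,1,1)$ with affine equation
\[
\lambda_0(1+\gamma\lambda_1\lambda_2)=\lambda_1+\lambda_2,
\]
and let $Z=\Phi^{-1}(D)$. The divisor $D$ is $G$-stable, and hence so is $Z$. The only $P$-fixed point of $T$ is $(\infty,o,o)$, and its image $(\infty,0,0)$ is not on $D$. So $P$ acts freely on $Z$.

We check that $Z$ is smooth. Let $(\lambda_0,\lambda_1,\lambda_2)\in D$, and let $\ell_j$ be the line through this point along which only $\lambda_j$ varies. The equation of $D$ is linear in each variable, so $\ell_j$ either lies in $D$ or meets it transversally. It is therefore enough to find $j$ such that $\ell_j\not\subseteq D$ and the $j$th factor of $\Phi$ is smooth over $\lambda_j$.

Suppose first that $\lambda_0=\infty$. The slice of $D$ over $\lambda_0=\infty$ is the graph of $\lambda_2=-1/(\gamma\lambda_1)$, which contains neither $\ell_1$ nor $\ell_2$. By the choice of $\gamma$, one of $\lambda_1,\lambda_2$ is not in $\Sigma$, and we use that index.

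Now suppose that $\lambda_0\neq\infty$. We can use $j=0$ unless $\ell_0\subseteq D$. In that case $\lambda_1$ and $\lambda_2$ are finite, $\lambda_2=-\lambda_1$, and $\gamma\lambda_1^2=1$, so neither lies in $\Sigma$. The inclusion $\ell_1\subseteq D$ forces $\lambda_0=\lambda_2$, and $\ell_2\subseteq D$ forces $\lambda_0=\lambda_1$. These cannot both hold, because $\lambda_1\neq\lambda_2$. Thus $Z$ is smooth of dimension $2p-2$.

Finally,
\[
\cO_T(-Z)=\cO_{\PP^1}(-p)\boxtimes\pi^*\cO(-1)\boxtimes\pi^*\cO(-1).
\]
By Proposition~\ref{pencil} and the K\"unneth formula, the cohomology of this sheaf has dimension $p-1$ and is concentrated in degree $2p-1$. Also $H^*(T,\cO_T)=k$. The sequence $0\to\cO_T(-Z)\to\cO_T\to\cO_Z\to0$ gives the stated cohomology of $Z$, and in particular $Z$ is connected.
\end{proof}

\section{The family}\label{Family section}

Let $Z$ be as in Theorem~\ref{Main action}. Its dimension $n=2p-2$ is divisible by $4$. Put $M=H^n(Z,\cO_Z)$ and $\overline Z=Z/P$, and write $M^P$ and $M_P$ for the invariants and coinvariants. Recall that $H^i(P,k)$ is one-dimensional for every $i\geq0$. Since $\tau$ inverts $P$, it acts on $H^i(P,k)$ by $(-1)^{\lceil i/2\rceil}$.

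\begin{lemma}\label{signs}
With this notation:
\begin{enumerate}
\item The natural map $H^i(P,k)\to H^i(\overline Z,\cO)$ is an isomorphism for $0\leq i\leq n$. In particular, Frobenius is bijective on $H^*(\overline Z,\cO)$.
\item The involution $\tau$ acts by $-1$ on $M^P$ and by $+1$ on $M_P$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cover $Z\to\overline Z$ is \'etale, so there is a spectral sequence
\[
H^a(P,H^b(Z,\cO))\Longrightarrow H^{a+b}(\overline Z,\cO),
\]
compatible with $\tau$ and with Frobenius. Its only nonzero rows are $b=0$ and $b=n$, and the abutment vanishes in degrees above $n$. Hence the differential
\[
d_a:H^a(P,M)\to H^{a+n+1}(P,k)
\]
is surjective for $a=0$ and bijective for $a\geq1$.

Since $\dim M=p-1$, every Jordan block of $\sigma$ on $M$ has size less than $p$, and so it contributes one dimension to $H^1(P,M)$. As $d_1$ is bijective, there is exactly one block. Then $M^P$ is one-dimensional and $d_0$ is bijective as well. This proves (1), because Frobenius is bijective on $H^i(P,k)=H^i(P,\FF_p)\otimes k$.

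It also shows that $\tau$ acts on $M^P\cong H^{n+1}(P,k)$ by $(-1)^{n/2+1}=-1$. The element $\nu=\sigma-\sigma^{-1}$ of $k[P]$ is a unit multiple of $\sigma-1$, so $\nu^{p-2}$ induces an isomorphism $M_P\to M^P$. We have $\tau\nu=-\nu\tau$, and $p-2$ is odd. Therefore $\tau$ acts on $M_P$ by $+1$.
\end{proof}

Let $E$ be an elliptic curve over $k$ and let $s\in E(k)$ satisfy $ps=0$. Then $G$ acts on $E$, with $\sigma$ acting as translation by $s$ and $\tau$ as $-1$. The diagonal action of $P$ on $E\times Z$ is free. We write
\[
Y(E,s)=(E\times Z)/P.
\]
This is a smooth projective variety of dimension $n+1$, and $\tau$ acts nontrivially on it. Its invariant cohomology depends on whether $s$ is zero.

\begin{proposition}\label{general fiber}
If $s\neq0$, then $H^i(Y(E,s),\cO)^\tau=0$ for all $i>0$.
\end{proposition}

\begin{proof}
Put $Y=Y(E,s)$. The isogeny $E\to E'=E/P$ is \'etale, and the projection $g:Y\to E'$ pulls back along it to $E\times Z\to E$. So $g_*\cO_Y=\cO_{E'}$, and the only other nonzero direct image is the vector bundle $\mathcal M=R^ng_*\cO_Y$. The pullback of $\mathcal M$ to $E$ is $\cO_E\otimes M$, with the diagonal action of $G$. By the Leray spectral sequence, the cohomology of $\cO_Y$ in positive degrees consists of
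\[
H^1(E',\cO_{E'}),\qquad H^0(E',\mathcal M),\qquad H^1(E',\mathcal M).
\]
We claim that $\tau$ acts by $-1$ on each of them.

For the first this is clear. The second is $H^0(E,\cO_E\otimes M)^P=M^P$, and Lemma~\ref{signs} applies. By Serre duality, the third is dual to
\[
H^0(E',\mathcal M^\vee\otimes\omega_{E'})=\big(M^\vee\otimes H^0(E,\omega_E)\big)^P=(M_P)^\vee\otimes H^0(E,\omega_E),
\]
where we used that translations act trivially on $H^0(E,\omega_E)$. Here $\tau$ acts by $+1$ on the first factor, by Lemma~\ref{signs}, and by $-1$ on the second.
\end{proof}

\begin{proposition}\label{special fiber}
Suppose that $E$ is supersingular, so that $s=0$. The stable part of $H^i(Y(E,0),\cO)^\tau$ is one-dimensional if $0\leq i\leq n$ and $i\equiv0,3\pmod 4$, and it is zero otherwise.
\end{proposition}

\begin{proof}
We have $Y(E,0)=E\times\overline Z$, so
\[
H^i(Y(E,0),\cO)=H^i(\overline Z,\cO)\oplus\big(H^1(E,\cO)\otimes H^{i-1}(\overline Z,\cO)\big).
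\]
This decomposition is compatible with $\tau$ and with Frobenius. Frobenius kills the second summand because $E$ is supersingular. By Lemma~\ref{signs} it is bijective on the first, which is $H^i(P,k)$ for $i\leq n$ and zero for $i>n$. Finally, $(-1)^{\lceil i/2\rceil}=1$ exactly when $i\equiv0,3\pmod4$.
\end{proof}

It remains to put these varieties in one family.

\begin{proof}[Proof of Theorem~\ref{Main family}]
The Legendre family over $\mathbb A^1\setminus\{0,1\}$ has both ordinary and supersingular fibers. Its generic fiber is ordinary, so it acquires a point of order $p$ over a finite extension of the function field. Let $C$ be the normalization of the base in that extension, and let $\mathcal E\to C$ be the pulled back family. The point extends to a section $s$ of $\mathcal E$ with $ps=0$, and $s$ vanishes at only finitely many points. Choose a point $0\in C$ with $\mathcal E_0$ supersingular, and remove from $C$ all zeros of $s$ other than $0$.

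The group $G$ acts on $\mathcal E$ over $C$, through translation by $s$ and $-1$. The diagonal action of $P$ on $\mathcal E\times Z$ is free because it is free on $Z$. So $Y=(\mathcal E\times Z)/P$ is smooth and projective over $C$, with fibers $Y_c=Y(\mathcal E_c,s(c))$. Apply Lemma~\ref{involution} to the involution $\tau$ of $Y$ to obtain $f:X\to C$. Then (1) follows from Proposition~\ref{general fiber}, and (2) follows from Proposition~\ref{special fiber}.

By (1), the sheaves $R^if_*\cO_X$ with $i>0$ are supported at $0$. Their stalks there have finite length and so equal their completions. The last assertion now follows from Lemma~\ref{lifting}.
\end{proof}

\begin{remark}
The total dimension of $H^*(X_0,\FF_p)$ is $p$. The $m$-fold fiber power of $f$ still satisfies (1) of Theorem~\ref{Main family}, and for its special fiber the total dimension is $p^m$. The group $H^2(X_0,\cO)$ is one-dimensional and killed by Frobenius, in agreement with Proposition~\ref{positive cases}(1).
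\end{remark}

\begin{remark}
This section uses only the properties of $Z$ listed in Theorem~\ref{Main action} and the divisibility of $n$ by $4$. If $p\equiv1\pmod4$, we may take for $Z$ the divisor $u(y)=\pi(x)$ in $\PP^1\times W$. It is smooth because over each point of $\Lambda$ one of $u$ and $\pi$ is smooth. It avoids $(\infty,o)$, and its cohomology is computed as before. This gives families of relative dimension $p$. In particular, there are families of fivefolds in characteristics $3$ and $5$.
\end{remark}

\section{\texorpdfstring{$F$}{F}-nilpotent rings in families}\label{Ring section}

We pass from Theorem~\ref{Main family} to commutative algebra by taking cones.

\begin{proof}[Proof of Theorem~\ref{Main rings}]
Let $f:X\to C$ be as in Theorem~\ref{Main family}, and put $d=2p-1$. Let $\mathcal B_c=F_*\cO_{X_c}/\cO_{X_c}$. These sheaves are the restrictions to the fibers of a single vector bundle, namely the cokernel of the relative Frobenius of $X$ over $C$. By relative Serre vanishing and Serre duality, a sufficiently high power $L$ of an $f$-ample line bundle has the following properties, for all $c\in C$ and all $m\geq1$:
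\begin{enumerate}
\item[(a)] $H^i(X_c,L^m)=0$ for $i>0$, and $H^i(X_c,L^{-m})=0$ for $i<d$.
\item[(b)] $H^{d-1}(X_c,\mathcal B_c\otimes L^{-m})=0$.
\end{enumerate}
We may also assume that $R=\bigoplus_{m\geq0}H^0(X,L^m)$ is generated in degree one over $H^0(C,\cO_C)$. By (a), the algebra $R$ is flat over $C$, and its fibers are the normal rings $R_c=\bigoplus_{m\geq0}H^0(X_c,L^m)$.

Let $\fm$ be the homogeneous maximal ideal of $R_c$. Then $H^0_\fm(R_c)=H^1_\fm(R_c)=0$, and for $i\geq1$ there are isomorphisms
\[
H^{i+1}_\fm(R_c)\cong\bigoplus_{m\in\ZZ}H^i(X_c,L^m)
\]
compatible with Frobenius. For $1\leq i<d$ only the summand $H^i(X_c,\cO)$ can be nonzero, by (a). Theorem~\ref{Main family}(2) now shows that $R_0$ has $F$-depth $4$, which is less than $2p=\dim R_0$.

Let $c\neq0$. By Theorem~\ref{Main family}(1), the ring $R_c$ is Cohen--Macaulay and $H^{d+1}_\fm(R_c)$ lives in negative degrees. The kernel of
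\[
F:H^d(X_c,L^{-m})\to H^d(X_c,L^{-pm})
\]
is a quotient of $H^{d-1}(X_c,\mathcal B_c\otimes L^{-m})$, so Frobenius is injective on $H^{d+1}_\fm(R_c)$ by (b). Also, $R_c$ is regular away from $\fm$. A Cohen--Macaulay $F$-injective graded ring with an isolated singularity and negative $a$-invariant is $F$-rational, by Fedder and Watanabe \cite{FW89}.
\end{proof}

After shrinking $C$ we may assume that $f_*L$ is free. We can then write $R_c=Q/I_c$ for a fixed polynomial ring $Q$ in $N$ variables. Recall that the cohomological dimension of $I_c$ is the largest $j$ with $H^j_{I_c}(Q)\neq0$.

\begin{corollary}
In the family of Theorem~\ref{Main rings} the following hold.
\begin{enumerate}
\item For $c\neq0$, every parameter ideal of $(R_c)_\fm$ is tightly closed. On the other hand, $(R_0)_\fm$ has a parameter ideal $\fq$ with $\fq^F\neq\fq^*$.
\item For $c\neq0$, the cohomological dimension of $I_c$ equals its height $N-2p$. The cohomological dimension of $I_0$ is $N-4$.
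\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion of (1) is the definition of $F$-rationality. By \cite[Theorem~A]{PQ19}, an excellent equidimensional local ring is $F$-nilpotent exactly when $\fq^F=\fq^*$ for all parameter ideals $\fq$, and this gives the second. For (2), Lyubeznik showed that the cohomological dimension of $I_c$ is $N$ minus the $F$-depth of $Q/I_c$ \cite{Lyu06}.
\end{proof}

Hartshorne and Speiser \cite{HS77} observed that the cohomological dimension of the ideal of $E\times\PP^1$ is smaller for supersingular $E$ than for ordinary $E$. Together with the corollary, this shows that in smooth projective families cohomological dimension is neither upper nor lower semicontinuous.

\begin{thebibliography}{BMS18}

\bibitem[BBK23]{BBK23} J.~Baudin, F.~Bernasconi and T.~Kawakami, \emph{The Frobenius-stable version of the Grauert--Riemenschneider vanishing theorem fails}, preprint, 2023.

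\bibitem[BER12]{BER12} P.~Berthelot, H.~Esnault and K.~R\"ulling, \emph{Rational points over finite fields for regular models of algebraic varieties of Hodge type $\geq1$}, Ann. of Math. (2) \textbf{176} (2012), 413--508.

\bibitem[BMS18]{BMS18} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{128} (2018), 219--397.

\bibitem[CR11]{CR11} A.~Chatzistamatiou and K.~R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory \textbf{5} (2011), 693--775.

\bibitem[Cre86]{Cre86} R.~Crew, \emph{Specialization of crystalline cohomology}, Duke Math. J. \textbf{53} (1986), 749--757.

\bibitem[FW89]{FW89} R.~Fedder and K.-i.~Watanabe, \emph{A characterization of $F$-regularity in terms of $F$-purity}, in: Commutative algebra (Berkeley, 1987), Math. Sci. Res. Inst. Publ. 15, Springer, 1989, 227--245.

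\bibitem[HS77]{HS77} R.~Hartshorne and R.~Speiser, \emph{Local cohomological dimension in characteristic $p$}, Ann. of Math. (2) \textbf{105} (1977), 45--79.

\bibitem[Ill79]{Ill79} L.~Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{12} (1979), 501--661.

\bibitem[Kol86]{Kol86} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. (2) \textbf{123} (1986), 11--42.

\bibitem[LL22]{LL22} S.~Li and T.~Liu, \emph{On the $u^\infty$-torsion submodule of prismatic cohomology}, preprint, 2022.

\bibitem[Lie15]{Lie15} C.~Liedtke, \emph{Arithmetic moduli and lifting of Enriques surfaces}, J. Reine Angew. Math. \textbf{706} (2015), 35--65.

\bibitem[Lyu06]{Lyu06} G.~Lyubeznik, \emph{On the vanishing of local cohomology in characteristic $p>0$}, Compos. Math. \textbf{142} (2006), 207--221.

\bibitem[Mum70]{Mum70} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

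\bibitem[PQ19]{PQ19} T.~Polstra and P.~H.~Quy, \emph{Nilpotence of Frobenius actions on local cohomology and Frobenius closure of ideals}, J. Algebra \textbf{529} (2019), 196--225.

\bibitem[Sch88]{Sch88} C.~Schoen, \emph{On fiber products of rational elliptic surfaces with section}, Math. Z. \textbf{197} (1988), 177--199.

\bibitem[Ser58]{Ser58} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, in: Symposium internacional de topolog\'{\i}a algebraica, Mexico City, 1958, 24--53.

\bibitem[ST17]{ST17} V.~Srinivas and S.~Takagi, \emph{Nilpotence of Frobenius action and the Hodge filtration on local cohomology}, Adv. Math. \textbf{305} (2017), 456--478.

\end{thebibliography}

\end{document}
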